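\documentclass[a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathrm D}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Existence and convergence of discrete conformal immersions in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth conformal immersion of a closed surface into $\R^3$ is a $C^1$-limit of polyhedral surfaces whose length cross-ratios are prescribed exactly. The triangulations are given in advance and need only have angles bounded from below. As a consequence, Garsia's conformal embedding theorem holds for fine triangulated surfaces of every genus, and fine triangulated spheres can be everted without changing any length cross-ratio. On Delaunay meshes we also prove an elliptic estimate for the discrete Dirac operator of Lam and Pinkall. It yields finite conformal deformations with prescribed change in mean curvature half-density, and their convergence to the smooth ones.
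\end{abstract}

\maketitle

\section{Introduction}

Every closed Riemann surface has a smooth conformal embedding into Euclidean three-space \cite{Gar,Rue}. The same problem can be posed for polyhedra. Given a triangulation with a discrete conformal structure, one asks whether its vertices can be placed in $\R^3$ so as to realize that structure, and whether the resulting polyhedra approach smooth conformal immersions. We use the notion of conformality introduced by Luo \cite{Luo,BPS}.

\begin{definition}
Two discrete metrics $\ell,\tilde\ell:E\to\R_{>0}$ on a triangulated surface are \textbf{conformally equivalent} if $\tilde\ell_{ij}=e^{(u_i+u_j)/2}\ell_{ij}$ for some $u:V\to\R$. Equivalently, they have the same \textbf{length cross-ratios} $\ell_{il}\ell_{jk}/(\ell_{lj}\ell_{ki})$ on all pairs of adjacent faces $ijk$, $ilj$. A realization $f:V\to\R^3$ is \textbf{conformal to} $\ell$ if the lengths $|f_j-f_i|$ are conformally equivalent to $\ell$.
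\end{definition}

The intrinsic theory is well developed. There is a uniformization theorem \cite{GLSW}, and Rivin's theorem \cite{Riv} realizes every class on the sphere by an inscribed convex polyhedron. Both allow the triangulation to change. Analogues of the Rodin--Sullivan convergence theorem \cite{RS} are proved in \cite{Bue,GLW,LSW,WZ,LWZ}. In all of them the target has constant curvature.

For surfaces in space, Lam and Pinkall \cite{LP} developed the linearized theory. They introduced a discrete Dirac operator $\D$. Assuming $\dim\Ker\D=4$, they parametrized the infinitesimal conformal deformations of a polyhedral sphere by the change in mean curvature half-density. Finite conformal deformations have been computed numerically, by discretizing the smooth Dirac equation \cite{CPS} or by imposing the length cross-ratios as constraints \cite{Sol}. We know of no earlier existence or convergence theorem for these constraints near a general surface in space. The isometric embedding theorem of Burago and Zalgaller \cite{BZ} does not provide one, since it adds vertices.

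Throughout, $(M,ds^2)$ is a smooth closed connected oriented Riemannian surface of genus $g$.

\begin{definition}\label{def:mesh}
A \textbf{mesh} is a simplicial triangulation of $M$ by shortest geodesics, of lengths $d_{ij}$, together with a discrete metric $\ell$. Its \textbf{size} $h$ is the largest diameter of a face. It is \textbf{$\theta$-regular} if all angles of the Euclidean triangles given by $\ell$ are at least $\theta$ and $|\log(\ell_{ij}/d_{ij})|\le d_{ij}^2/\theta$. For $f:V\to\R^3$ and $F:M\to\R^3$ we put
\[
\|f-F\|=\max_i|f_i-F(i)|+\max_{ij}\frac{|(f_j-f_i)-(F(j)-F(i))|}{\ell_{ij}}.
\]
\end{definition}

For example, $\ell$ may consist of the geodesic lengths, or of the chord lengths of a surface in space. No Delaunay condition is imposed, and the faces may have very different sizes. Our main result says that the limits of discrete conformal immersions are exactly the conformal immersions.

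\begin{theorem}[Existence and convergence]\label{thm:main}
Let $F:M\to\R^3$ be a smooth immersion and let $\theta>0$.
\begin{enumerate}
\item Suppose $F$ is conformal and $\varepsilon>0$. Then every $\theta$-regular mesh of sufficiently small size has a realization $\tilde f$ conformal to $\ell$ with $\|\tilde f-F\|\le\varepsilon$. The polyhedron $\tilde f$ is immersed, and it is embedded if $F$ is.
\item If moreover $F$ is not isothermic, in particular if $g=0$, one can achieve $\|\tilde f-F\|\le Ch$ with $C$ independent of the mesh.
\item Conversely, suppose that a sequence of $\theta$-regular meshes with $h\to0$ has conformal realizations with $\|\tilde f-F\|\to0$. Then $F$ is conformal.
\end{enumerate}
\end{theorem}

Isothermic immersions are recalled in Definition \ref{def:iso}. Applying the theorem to a conformal embedding gives a discrete version of Garsia's theorem.

\begin{corollary}\label{cor:garsia}
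For every $(M,ds^2)$ and $\theta>0$ there is $h_0>0$ such that every $\theta$-regular mesh of size less than $h_0$ is conformally equivalent to an embedded polyhedron in $\R^3$ with the same triangulation.
\end{corollary}

Some condition on the mesh is necessary. For every $g\ge1$ and $n\ge3$ there are discrete conformal classes with $n$ vertices that have no realization in any triangulation (Example \ref{ex:no}).

The construction also works in families.

\begin{theorem}\label{thm:family}
Let $F_t$, $t\in[0,1]$, be a path of non-isothermic conformal immersions, continuous in $C^\infty$. On every $\theta$-regular mesh of sufficiently small size there is a continuous path $\tilde f_t$ of immersed realizations conformal to $\ell$ with $\|\tilde f_t-F_t\|\le Ch$. If $F_t$ is isometric and $\ell$ consists of its chord lengths, then $\tilde f_t=F_t|_V$.
\end{theorem}

In particular, a fine triangulated sphere can be turned inside out through immersed polyhedra with constant length cross-ratios (Example \ref{ex:eversion}).

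We then turn to the Dirac operator. Call a $\theta$-regular mesh \textbf{strongly $\theta$-regular} if the signed areas of its circumcentric dual cells satisfy
\[
A_i:=\tfrac18\sum_j(\cot\angle jki+\cot\angle ilj)\,\ell_{ij}^2\ \ge\ \theta\max_j\ell_{ij}^2 .
\]
After decreasing $\theta$, this holds for all regular Delaunay meshes (Example \ref{ex:delaunay}). We write $\cD$ for the smooth Dirac operator of $F$, $H$ for its mean curvature, $\alpha_{ij}$ for the dihedral angles between face normals, and $\chi_i$ for the piecewise linear hat function at $i$.

\begin{theorem}[Prescribed change in mean curvature half-density]\label{thm:dirac}
Let $F$ be a smooth isometric immersion of $(M,ds^2)$. Consider strongly $\theta$-regular meshes of sufficiently small size, carrying the chord lengths of $f=F|_V$.
\begin{enumerate}
\item The discrete Dirac operator of $f$ satisfies $\dim\Ker\D\le\dim\Ker\cD$.
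\item Suppose that $F$ is not isothermic and $\dim\Ker\cD=4$. There are $\delta>0$ and a $(6g+1)$-dimensional space $\mathcal S$ of smooth functions, both independent of the mesh, with the following property. For every continuous $\varrho:M\to[-\delta,\delta]$ there are $r\in\mathcal S$ and a realization $\tilde f$ conformally equivalent to $f$ with
\[
\frac12\sum_j(\tilde\alpha_{ij}-\alpha_{ij})\,|f_j-f_i|=2\int_M\chi_i\,(\varrho+r)\,dA\qquad\text{for all } i\in V.
\]
After normalizing by a similarity, the solution is unique in a neighbourhood of $f$ of mesh-independent size. If $g=0$, then $\mathcal S$ consists of the constants.
\item As $h\to0$ in (2), $r$ converges to some $r_\infty$, and $\|\tilde f-\tilde F\|\to0$ for a conformal immersion $\tilde F\in W^{2,p}$, $p>2$, with $\tilde H|d\tilde F|=(H+\varrho+r_\infty)|dF|$.
\end{enumerate}
\end{theorem}

Part (2) is a nonlinear version of Theorems 1.4 and 10.2 of \cite{LP}. Part (1) verifies their hypothesis $\dim\Ker\D=4$ on fine meshes of every embedded mean convex surface (Example \ref{ex:convex}).

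Our approach follows the spin transformations of the smooth theory \cite{KPP}. As in \cite{LP}, the unknowns are a scale factor at each vertex and a rotation of each face. The main difficulty is to invert the linearized equations with bounds that do not deteriorate under refinement.

Section \ref{sec:conf} proves Theorem \ref{thm:main}(3), and Section \ref{sec:smooth} treats the smooth theory. The equations for finite deformations are set up in Section \ref{sec:def}. Their linearization is inverted in Section \ref{sec:lin}, which leads to Theorems \ref{thm:main} and \ref{thm:family} in Section \ref{sec:ex}. Theorem \ref{thm:dirac} is proved in Sections \ref{sec:dirac} and \ref{sec:half}. Examples and open problems close the paper.

\section{Notation}\label{sec:not}

All meshes are $\theta$-regular and $h$ is small. Constants $c,C>0$ may depend on $M$, $\theta$, the smooth immersion and an exponent $p$, but never on the mesh. They can be chosen uniformly when the immersion varies in a $C^\infty$-compact set.

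Let $V,E,\mathcal F$ be the sets of vertices, edges and faces. Let $h_T$ and $h_i$ be the diameters of the face $T$ and of the star of $i$. Vertex degrees are bounded, and $h_T$, $h_i$, $\ell_e$ are comparable for incident cells. An oriented edge $e=ij$ has a left face $T_+$ and a right face $T_-$. For functions $u$ on $V$ and $Z$ on $\mathcal F$ we put
\[
du(e)=u_j-u_i,\qquad dZ(e)=Z_+-Z_-.
\]
A sum $\sum_e$ contains each unoriented edge once.

Riemannian barycentric coordinates identify each face with a flat triangle, with metric distortion $1+O(h)$ \cite{DGW}. This gives meaning to piecewise linear functions and to constant $1$-forms on a face. The linear interpolant $\hat G$ of a smooth function $G$ satisfies $|d\hat G-dG|\le Ch_T$ on $T$.

We consider pairs $x=(u,Z)\in X:=\R^V\times(\R^3)^{\mathcal F}$, and pairs $y=(\rho,U)$ with $\rho:V\to\R$ and $U:E\to\R^3$. Their norms are
\begin{align*}
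\|x\|_{1,p}^p&=\sum_ih_i^2|u_i|^p+\sum_Th_T^2|Z_T|^p+\sum_e\ell_e^{2-p}\big(|du(e)|^p+|dZ(e)|^p\big),\\
\|y\|_p^p&=\sum_ih_i^{2-2p}|\rho_i|^p+\sum_e\ell_e^{2-2p}|U_e|^p .
\end{align*}
These are discrete $W^{1,p}$ and $L^p$ norms. We write $X_p$ for $X$ with the first norm.

Identify $\R\times\R^3$ with the quaternions $\mathbb H$. Let $\hat x:M\to\mathbb H$ be the piecewise linear function whose value at $i$ is $u_i$ plus the average of the $Z_T$ with $T\ni i$. Then $\|\hat x\|_{W^{1,p}}\le C\|x\|_{1,p}$, and on each face $\hat x$ differs from the values of $x$ by a bounded sum of nearby differences $du$, $dZ$. The theorems of Sobolev and Rellich therefore give:
\begin{enumerate}
\item[(S1)] If $p>2$, then $\max|x|\le C\|x\|_{1,p}$.
\item[(S2)] If $h\to0$ and $\|x\|_{1,p}$ stays bounded, then a subsequence of the $\hat x$ converges weakly in $W^{1,p}$ and strongly in $L^p$. The step functions $Z$ converge in $L^p$ to the imaginary part of the limit. For $p>2$ the convergence is uniform.
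\end{enumerate}

To pass from $p=2$ to $p>2$ we use the quantitative form of \v Sne\u\i berg's theorem \cite[Theorem A.1]{ABES}. For a similar use in finite element theory see \cite{Gan}. Suppose an operator between two complex interpolation scales, indexed by $p\in[\frac32,3]$, is bounded at the endpoints and invertible at $p=2$. The theorem says that it is invertible for $p$ near $2$. The range of $p$ and the bound for the inverse depend only on the given bounds.

\begin{lemma}\label{lem:scale}
For $p\in[\frac32,3]$, the complexified spaces with norms $\|\cdot\|_{1,p}$ and $\|\cdot\|_p$, and their duals, form complex interpolation scales with constants independent of the mesh.
\end{lemma}

\begin{proof}
The norm $\|\cdot\|_p$ is the $L^p$ norm of the values divided by the squared local size, for a measure independent of $p$. Similarly, the norms $\big(\sum h_i^{2-p}|u_i|^p+\sum h_T^{2-p}|Z_T|^p\big)^{1/p}$ on $X$ form a scale $X_p^0$.

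For $\lambda\in W^{1,p}(M,\mathbb H)$, define $Q\lambda\in X$ by averaging the real part over vertex stars and the imaginary part over faces. By Poincar\'e's inequality, the maps
\[
X_p\to W^{1,p}\times X^0_p,\quad x\mapsto(\hat x,\,x-Q\hat x),\qquad\qquad W^{1,p}\times X^0_p\to X_p,\quad(\lambda,x')\mapsto Q\lambda+x'
\]
are uniformly bounded. Their composition is the identity, so $X_p$ is a retract of an interpolation scale. The duals follow from the duality theorem for complex interpolation.
\end{proof}

\section{Conformal equivalence}\label{sec:conf}

Let $F$ be a conformal immersion with $|dF|^2=e^{2\varphi}ds^2$. The following is the chordal form of the cubic estimate in \cite{GLW}.

\begin{lemma}\label{lem:cubic}
Define $\sigma_e$ by $e^{(\varphi(i)+\varphi(j))/2}\ell_{ij}=e^{\sigma_e}|F(j)-F(i)|$. Then $|\sigma_e|\le C\ell_e^2$.
\end{lemma}

\begin{proof}
Expand along the geodesic $ij$ about its midpoint $m$. This gives $|F(j)-F(i)|=e^{\varphi(m)}d_{ij}(1+O(d_{ij}^2))$ and $\frac12(\varphi(i)+\varphi(j))=\varphi(m)+O(d_{ij}^2)$.
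\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $u$ be the scale factor of $\tilde f$. The ratios $|\tilde f_j-\tilde f_i|/\ell_{ij}$ are bounded above and below, so $u$ is bounded. Let $\vartheta_i^T$ be the angle of $T$ at $i$ for $\ell$ minus the same angle for $\tilde f$. Both angle sums at a vertex tend to $2\pi$, so $\sum_{T\ni i}\vartheta^T_i\to0$ uniformly in $i$.

Suppose $F$ is nowhere conformal on a closed disc. Then the oscillation of $u$ on every face meeting the disc is at least $c$. The angles of a triangle are the gradient of a function of the logarithms of the opposite sides. This function extends to a convex $C^1$ function on $\R^3$. At a non-degenerate triangle its Hessian is positive definite transversally to $(1,1,1)$ \cite[Section 4]{BPS}. Hence $\sum_{i\in T}\vartheta_i^Tu_i\ge c$ on these faces.

Take a smooth nonzero function $\psi\ge0$ supported in the disc, and put $\psi_T=\max_{i\in T}\psi(i)$. Then
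\[
o(1)\sum_T\psi_T^2\ge\sum_T\sum_{i\in T}\psi(i)^2\vartheta_i^Tu_i\ge\sum_T\big(c\psi_T^2-C\psi_Th_T\big)\ge\frac c2\sum_T\psi_T^2-C\sum_Th_T^2 .
\]
This is impossible, because $\sum h_T^2$ is bounded and $\sum\psi_T^2\to\infty$.
\end{proof}

\section{Isothermic surfaces}\label{sec:smooth}

Let $F$ be a smooth conformal immersion with normal $N$. For $\R^3$-valued $1$-forms we write $\ip{\alpha\wedge\beta}=\sum_k\alpha_k\wedge\beta_k$. For $\lambda=u+Z:M\to\mathbb H$ put
\[
\eta(\lambda)=u\,dF+dF\times Z,\qquad \cD\lambda=-dF\wedge d\lambda=\ip{dF\wedge dZ}+d\eta(\lambda).
\]
The Dirac operator $\cD$ is elliptic and formally self-adjoint \cite{KPP}. Its kernel contains the constants. Fix closed forms $\omega_1,\dots,\omega_{2g}$ representing a basis of $H^1(M,\R)$, and put
\[
P(\lambda)=\Big(\int\omega_k\wedge\eta(\lambda)\Big)_k\in\R^{6g}.
\]
For $a\in(\R^3)^{2g}$ we write $\omega_a=\sum_k a_k\omega_k$.

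\begin{definition}\label{def:iso}
$F$ is \textbf{isothermic} if there is a smooth closed $\R^3$-valued $1$-form $\tau\not\equiv0$ on $M$ with $\ip{\tau\wedge\eta(\lambda)}=0$ for all $\lambda$.
\end{definition}

The algebraic condition says that $\tau=dF\circ S$ with $S$ symmetric and trace-free. Closedness says that $S$ is the real part of a holomorphic quadratic differential and commutes with the shape operator. So $F$ is isothermic exactly when some holomorphic quadratic differential $q\neq0$ is real on the principal directions at all non-umbilic points. In this global sense no sphere is isothermic.

\begin{lemma}\label{lem:coker}
Suppose $F$ is not isothermic. If $W\in L^2(M,\R^3)$ and $a$ satisfy
\[
\int\ip{W,d\eta(\lambda)}+\int\ip{\omega_a\wedge\eta(\lambda)}=0
\]
for all smooth $\lambda$, then $a=0$ and $W$ is constant.
\end{lemma}

\begin{proof}
The distribution $\cD W$ is smooth, so $W$ is smooth. After integration by parts, $\tau=\omega_a-dW$ satisfies the condition in Definition \ref{def:iso}. Hence $\tau=0$.
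\end{proof}

The next lemma removes the isothermic case. The use of corrugations to correct the conformal class goes back to Garsia \cite{Gar}. Kuwert and Sch\"atzle \cite{KS} use second variations for the same purpose at isothermic immersions.

\begin{lemma}\label{lem:dense}
Every smooth conformal immersion of $M$ is a $C^1$-limit of smooth conformal immersions that are not isothermic.
\end{lemma}

\begin{proof}
Assume $g\ge1$. Let $\Phi$ be the projection from Beltrami differentials to Teichm\"uller space, which has real dimension $d$. In a chart centred at $M$ we have $\Phi(\mu)=\Phi'(\mu)+O(\|\mu\|_\infty^2)$. Here $\Phi'(\mu)$ is the functional $q\mapsto\int\mu q$ on holomorphic quadratic differentials \cite{Hub}.

Point evaluations span the dual of the space of these differentials. We can therefore choose disjoint closed coordinate discs, on which $|dF|^2=e^{2\phi}|dz|^2$, bump functions $a_k$ supported in them, and unit complex numbers $\nu_k$ such that the vectors
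\[
v_k=\Phi'\big(\tfrac18a_k^2e^{-2\phi}\nu_k^2\big),\qquad k=1,\dots,d,
\]
form a real basis. For $y\in[-1,1]^d$ let $\nu_k'=\nu_k$ if $y_k\ge0$, and $\nu_k'=\sqrt{-1}\,\nu_k$ otherwise. For small $\delta>0$ put
\[
G=F+\delta^{3/2}\sum_k\sqrt{|y_k|}\,a_k\sin\big(\operatorname{Re}(\bar\nu_k'z)/\delta\big)N .
\]

We modify $G$ once more near a point outside the discs. There the surface is a graph over its tangent plane, with coordinate $s\in\R^2$. Using a cutoff supported in $|s|\le2\delta$, replace the height function by $|s|^2$ on $|s|\le\delta$. This changes the metric by $O(\delta^2)$ and its first derivatives by $O(\delta)$.

The immersion $G$ depends continuously on $y$, and it is $O(\delta^{1/2})$-close to $F$ in $C^1$. The Beltrami differential of its metric is bounded in $C^1$ and equals
\[
\mu=\frac\delta4\sum_ky_ka_k^2e^{-2\phi}\nu_k^2\cos^2\big(\operatorname{Re}(\bar\nu_k'z)/\delta\big)+O(\delta^{3/2}).
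\]
By the Riemann--Lebesgue lemma, $\Phi(\mu)=\delta\big(\sum y_kv_k+o(1)\big)$ uniformly in $y$. Brouwer's theorem gives a $y$ with $\Phi(\mu)=0$.

For this $y$, the normalized solution of the Beltrami equation on the universal cover commutes with the deck group. It descends to a smooth diffeomorphism $\psi$ of $M$, and $G\circ\psi^{-1}$ is conformal. As $\delta\to0$ we have $\mu\to0$ in $C^{1/2}$. So $\psi$ tends to the identity uniformly, and in $C^1$ by the Schauder estimates.

Finally, $G$ contains a cap of a paraboloid of revolution. Let $z$ be a rotationally symmetric conformal coordinate on the cap. If $q=\kappa(z)\,dz^2$ is holomorphic and real on the principal directions, then $z^2\kappa(z)$ is holomorphic, real, and zero at the origin. Thus $q=0$, and $G$ is not isothermic.
\end{proof}

\section{Conformal deformations in $\R^3$}\label{sec:def}

Let $f=F|_V$ be the inscribed realization, with face normals $N_T$. On $T$ we have $df-dF=O(h_T)$ and $N_T-N=O(h_T)$. Write $\vec e=df(e)$, and let $\Pi_e$ be the orthogonal projection onto $\vec e^{\,\perp}$. Let $w_{T,e}$ be half the cotangent of the angle of $f(T)$ opposite to $e$.

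We first recall the linear theory \cite[Theorem 5.1 and Definition 8.1]{LP}. For $x=(u,Z)$ and an edge $e=ij$ oriented along $\partial T$, the formula
\[
\eta_T(e)=\tfrac12(u_i+u_j)\,\vec e+\vec e\times\big(Z_T+w_{T,e}\,du(e)N_T\big)
\]
defines a constant $1$-form $\eta_T$ on $T$. Put
\[
J_e=dZ(e)+du(e)\,(w_{+,e}N_++w_{-,e}N_-).
\]
The \textbf{discrete Dirac operator} is $\D x=(\rho,U)$, where
\[
\rho_i=\frac12\sum_{e\ni i}\ip{\vec e,dZ(e)},\qquad U_e=\eta_-(e)-\eta_+(e)=-\vec e\times J_e .
\]
It takes values in the space of pairs $(\rho,U)$ with $U_e\perp\vec e$. This space has dimension $|V|+2|E|=\dim X$. We also put $P(x)=(\int\omega_k\wedge\eta)_k$, where $\eta=\eta_T$ on $T$. Both $\D$ and $P$ are uniformly bounded on $X_p$.

We now define nonlinear versions for small $x$. Choose an edge $e_T$ of each face, oriented along $\partial T$. Let $B_T$ be the orientation-preserving linear map of the plane of $f(T)$ with the following two properties.
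\begin{itemize}
\item It multiplies the length of each side $e=ij$ by $\exp(\sigma_e+\frac12(u_i+u_j))$.
\item It turns $\vec e_T$ about $N_T$ through the angle $-w_{T,e_T}du(e_T)$.
\end{itemize}
Let $R_T$ be the exponential of the skew map $v\mapsto v\times Z_T$, and let $\tilde\eta_T=R_TB_T\,df$. Define
\begin{gather*}
\Delta_e=\tilde\eta_-(e)-\tilde\eta_+(e),\qquad \tilde U_e=\Pi_e\Delta_e,\qquad\tilde P=\Big(\int\omega_k\wedge\tilde\eta\Big)_k,\\
\tilde\alpha_e=\arcsin\Big\langle R_+N_+\times R_-N_-,\frac{\tilde\eta_+(e)}{|\tilde\eta_+(e)|}\Big\rangle,\qquad\tilde\rho_i=\frac12\sum_{e\ni i}(\tilde\alpha_e-\alpha_e)|\vec e\,| .
\end{gather*}
For $\tilde\alpha_e$ we fix an orientation of each edge. When all $\Delta_e$ vanish, the $\tilde\alpha_e$ are the dihedral angles of the deformed faces. Put $\Psi(x)=(\tilde\rho,\tilde U,\tilde P)$.

At $x=0$ and $\sigma=0$, the derivative of $\tilde\eta_T$ is $\eta_T$, and the derivative of $\tilde\alpha_e$ is $\ip{\vec e,dZ(e)}/|\vec e\,|$. So the derivative of $\Psi$ there is $(\D,P)$.

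\begin{lemma}\label{lem:nonlin}
Let $2<p\le3$. Then $\|\Psi(0)\|_p\le Ch$, and $\Psi(0)=0$ if $\sigma=0$. For small $\|x\|_{1,p}$,
\[
\|\Psi'(x)\dot x-(\D\dot x,P\dot x)\|_p\le C(\|x\|_{1,p}+h)\,\|\dot x\|_{1,p}.
\]
\end{lemma}

\begin{proof}
Each of $\tilde U_e/|\vec e\,|$ and $\tilde\alpha_e-\alpha_e$ is a smooth function $G(x_0,v,\sigma)$. Here $x_0=(u_i,Z_+)$, the vector $v$ lists $dZ(e)$ and the differences $du$ on the two faces at $e$, and $\sigma$ lists its five values there. The function also depends smoothly on the rescaled pair of triangles, which stays in a compact set.

If $v=0$ and $\sigma=0$, both faces are moved by the same similarity, so $G=0$. Hence $|G(0,0,\sigma)|\le C|\sigma|$ and
\[
\big|\big(G'(x_0,v,\sigma)-G'(0,0,0)\big)(\dot x_0,\dot v,0)\big|\le C(|v|+|\sigma|)|\dot x_0|+C(|x_0|+|v|+|\sigma|)|\dot v| .
\]
Take $p$-th powers and sum with the weights $\ell_e^{2-p}$. The claims for $\tilde\rho$ and $\tilde U$ follow from (S1) and $\sum\ell_e^{2-p}|\sigma_e|^p\le Ch^p$.

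For $\tilde P$, note that $\tilde\eta_T$ is a smooth function of the values of $x$ and $\sigma$ on $T$, and that $\int\omega_k\wedge df=0$. The claims follow again from (S1).
\end{proof}

Each face closes up, so $\sum_e\Delta_e=0$. To account for these three relations we add an unknown $b\in\R^3$. With $|T|$ the area of $T$, put
\[
b_{T,e}=|T|\,\Pi_e\Big(\sum_{e'\subset T}\Pi_{e'}\Big)^{-1}b,\qquad b_e=b_{+,e}+b_{-,e}.
\]
Then $b_{T,e}\perp\vec e$, $|b_{T,e}|\le Ch_T^2|b|$ and $\sum_{e\subset T}b_{T,e}=|T|\,b$.

\begin{lemma}\label{lem:close}
Let $p>2$ and let $\delta=\|x\|_{1,p}+h$ be small. Suppose $\tilde U_e=b_e$ for all $e$ and $\tilde P=0$. Then $b=0$ and $\tilde\eta=d\tilde f$ for a realization $\tilde f$ conformal to $\ell$. If it is translated so that $\int\tilde f\,dA=\int f\,dA$, then $\|\tilde f-F\|\le C\delta$.
\end{lemma}

\begin{proof}
The vectors $\tilde\eta_\pm(e)$ have equal length, so $\Delta_e$ is orthogonal to their sum. This sum makes an angle $O(\delta)$ with $\vec e$. Hence $|\Delta_e-b_e|\le C\delta|b_e|$. Summing over the edges gives $\operatorname{area}(M)|b|\le C\delta|b|$. Thus $b=0$ and all $\Delta_e$ vanish.

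So $\tilde\eta$ is a closed $1$-form, and it is exact by Poincar\'e duality. Its primitive has scale factor $u+\varphi$ with respect to $\ell$, by the definition of $\sigma$. Finally, $|d\tilde f-df|\le C\delta$ by (S1).
\end{proof}

\section{The linearized equation}\label{sec:lin}

Put $\mathcal L(x,b)=\big((U_e-b_e)_e,\,P(x)\big)$. The following estimate is the heart of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:right}
Let $\mathcal C$ be a $C^\infty$-compact set of non-isothermic conformal immersions. There is $p\in(2,3]$ such that, for all $F\in\mathcal C$ and all sufficiently fine $\theta$-regular meshes, $\mathcal L$ has a linear right inverse $\mathcal Q$ with $\|\mathcal Qy\|_{1,p}\le C\|y\|_p$. It depends continuously on $F$.
\end{proposition}

\begin{proof}
We first show that the adjoint $\mathcal L^*$ is uniformly bounded below for $p=2$. Its arguments are pairs $(W,a)$ with $W_e\perp\vec e$, and the dual norm of $W$ is $\|W\|^2=\sum\ell_e^2|W_e|^2$. Put $\gamma(e)=\vec e\times W_e$. Then $\mathcal L^*(W,a)$ is the functional
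\begin{equation}\label{eq:adj}
(x,b)\longmapsto\sum_e\ip{J_e,\gamma(e)}+\int\ip{\omega_a\wedge\eta}-\sum_e\ip{b_e,W_e}.
\end{equation}
Suppose there is a sequence with $h\to0$ and $\|W\|+|a|=1$ along which the norm of \eqref{eq:adj} tends to zero. We may assume that the immersions converge in $\mathcal C$ and that $a$ converges. We omit the sequence index.

\emph{Step 1: $\gamma$ is almost closed on each face.} Let $\kappa_T=\sum_{e\in\partial T}\gamma(e)$. Test \eqref{eq:adj} with $u=0$, $Z=\kappa$, $b=0$. The first term is $\sum|\kappa_T|^2$, the second is at most $Ch(\sum|\kappa_T|^2)^{1/2}$, and $\|x\|_{1,2}^2\le C\sum|\kappa_T|^2$. Hence $\sum|\kappa_T|^2\to0$.

Extend $\gamma$ to a Whitney $1$-form on $M$. Its $L^2$ norm is comparable to $\|W\|$. Let $\gamma_T$ be the constant form on $T$ with values $\gamma(e)-\kappa_T/3$ on $\partial T$. The piecewise constant form $(\gamma_T)$ differs from $\gamma$ by $o(1)$ in $L^2$.

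Since $\gamma(e)\perp\vec e$ on all three sides, the symmetric part of $\ip{\gamma_T,df}$ is $O(|\kappa_T|/h_T)$. So there are vectors $W_T$ with
\begin{equation}\label{eq:WT}
|\gamma(e)-\vec e\times W_T|\le C|\kappa_T|\qquad(e\subset T).
\end{equation}
The step function $(W_T)$ is bounded in $L^2$. Along a subsequence it converges weakly to some $W_\infty$, and $\gamma$ converges weakly to $dF\times W_\infty$.

\emph{Step 2: the weak limit vanishes.} Let $u:V\to\R$, and let $Z_T$ be the flat averages over the faces of a function $Z\in W^{1,2}$. Stokes' theorem, the cotangent formula and Step 1 give
\begin{equation}\label{eq:weak}
\sum_e\ip{J_e,\gamma(e)}=-\int\ip{dZ\wedge\gamma}+\int d\hat u\wedge*\ip{N,\gamma}+o(1)\,\|d\hat u\|_{L^2}.
\end{equation}
Here $*$ is the Hodge star and $\hat u$ is the linear extension of $u$.

Take $u$ and $Z$ from a smooth function $\lambda=u+Z$. In a positive orthonormal frame for $F$ we have $N\times F_1=F_2$ and $N\times F_2=-F_1$. Using this, the right side of \eqref{eq:weak} converges to
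\[
\int\ip{W_\infty,\,d(dF\times Z)+du\wedge dF}=\int\ip{W_\infty,d\eta(\lambda)}.
\]
The second term of \eqref{eq:adj} converges to its smooth counterpart. By Lemma \ref{lem:coker}, $a\to0$ and $W_\infty$ is constant. By \eqref{eq:WT}, the last sum in \eqref{eq:adj} converges to $\int\ip{b,W_\infty}\,dA$. Hence $W_\infty=0$.

\emph{Step 3: the convergence is strong.} Since $a\to0$, formula \eqref{eq:weak} with $u=0$ shows that $d\gamma\to0$ in $W^{-1,2}$. Also $\gamma\to0$ weakly in $L^2$. The Hodge decomposition on $M$ therefore gives $\gamma=d\xi+o(1)$ in $L^2$, where $\xi$ is bounded in $W^{1,2}(M,\R^3)$ and $\xi\to0$ in $L^2$.

We may take $\xi$ piecewise linear, by the following argument (compare \cite{Vee}). On each face take the affine map with derivative $\gamma_T$ and the same mean as $\xi$. By the trace and Poincar\'e inequalities, the maps of two adjacent faces differ on their common edge by at most $C\sum_\pm\|d\xi-\gamma_\pm\|_{L^2(T_\pm)}$. Averaging their values at each vertex gives a piecewise linear function that differs from $\xi$ by $o(1)$ in $W^{1,2}$.

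Regard the tangential part of $\xi$ as a vector field on $M$. Its symmetrized covariant derivative is the symmetric part of $\ip{d\xi,dF}$ plus $O(|\xi|)$. By Step 1 this tends to zero in $L^2$. Korn's inequality shows that the tangential part of $\xi$ tends to zero in $W^{1,2}$.

For the normal part, test \eqref{eq:adj} with $u_i=\ip{N(i),\xi_i}$, $Z=0$, $b=0$. Then $\|x\|_{1,2}$ is bounded and $d\hat u=\ip{N,\gamma}+o(1)$ in $L^2$. By \eqref{eq:weak}, $\ip{N,\gamma}\to0$ in $L^2$. Altogether $\gamma\to0$ in $L^2$, which contradicts $\|W\|+|a|=1$.

\emph{Step 4: exponents above two.} Let $\mathbf X_p=X_p\times\R^3$, and let $\mathbf Y_p$ be the target of $\mathcal L$ with the norm $\|\cdot\|_p$. Let $\Lambda$ be the Riesz map of $\mathbf X_2$, and let $p'$ be the conjugate exponent. By H\"older's inequality the operator
\[
\mathbf X_p\times\mathbf Y_{p'}^*\to\mathbf X_{p'}^*\times\mathbf Y_p,\qquad(\mathbf x,\mathbf w)\mapsto(\Lambda\mathbf x+\mathcal L^*\mathbf w,\ \mathcal L\mathbf x)
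\]
is uniformly bounded. Since $\mathcal L^*$ is bounded below, it is uniformly invertible for $p=2$. By Lemma \ref{lem:scale} and \v Sne\u\i berg's theorem, the same holds for some $p>2$. Let $\mathcal Qy$ be the first component of the preimage of $(0,y)$.
\end{proof}

\section{Existence of conformal realizations}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{thm:main}(1), (2) and Theorem \ref{thm:family}]
Let $F$ belong to a compact set $\mathcal C$ as in Proposition \ref{prop:right}. For $\mathbf x=(x,b)$ put $\mathcal N(\mathbf x)=\big((\tilde U_e-b_e)_e,\tilde P\big)$, and consider the map
\[
\mathbf x\longmapsto\mathcal Q\big(\mathcal L\mathbf x-\mathcal N(\mathbf x)\big).
\]
By Lemma \ref{lem:nonlin}, it has Lipschitz constant at most $\frac12$ on a ball in $\mathbf X_p$ whose radius is independent of the mesh. It moves the origin by at most $Ch$. For small $h$ it therefore has a unique fixed point in the ball, of norm at most $2Ch$.

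Applying $\mathcal L$ to the fixed point equation gives $\mathcal N(\mathbf x)=0$. Lemma \ref{lem:close} now yields a realization conformal to $\ell$ with $\|\tilde f-F\|\le Ch$. The fixed point depends continuously on $F$, and it is zero when $\sigma=0$.

If $F$ is isothermic, first replace it by a non-isothermic conformal immersion that is $C^1$-close to it, using Lemma \ref{lem:dense}.

In all cases $\tilde f-F$, as a map on $M$, has small supremum and small Lipschitz constant once $\varepsilon$ and $h$ are small. Hence $\tilde f$ is locally injective, and it is injective if $F$ is.
\end{proof}

\section{Discrete Dirac operator}\label{sec:dirac}

In this section and the next, meshes are strongly $\theta$-regular, $F$ is isometric, and $\ell$ consists of the chord lengths. Thus $\sigma=0$.

The elliptic estimate for $\D$ rests on a form of Minkowski's inequality for polygons (see \cite{BG,Izm}). Weyl \cite{Wey} used such inequalities to prove the infinitesimal rigidity of convex polyhedra.

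\begin{lemma}\label{lem:mink}
Let $\vec e_1,\dots,\vec e_n$ be the edges at the centre of a planar vertex star, in counterclockwise order. Suppose the dual cell has positive signed area. Consider a closed polygon with sides $a_j\vec e_j/|\vec e_j|$, where the $a_j$ are real and not all zero. If $\sum a_j|\vec e_j|=0$, then its signed area is negative.
\end{lemma}

\begin{proof}
Describe such polygons by their support numbers $s_j$. Let $s$ be the continuous function on the circle that equals $s_j$ in the direction of $\vec e_j$ and solves $s''+s=0$ in between. The area is
\[
\tfrac12\sum s_ja_j=\tfrac12\int(s^2-s'^2).
\]
By Wirtinger's inequality this quadratic form is negative definite, modulo translations, on the hyperplane $\int s=0$.

The dual cell, turned by a right angle, has support numbers $|\vec e_j|/2$ and positive area. So the form is negative definite, modulo translations, on the orthogonal complement of the dual cell. This complement is given by $\sum a_j|\vec e_j|=0$.
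\end{proof}

\begin{proposition}[Elliptic estimate]\label{prop:ell}
For all $x\in X$ we have $\|x\|_{1,2}\le C\big(\|\D x\|_2+\|\hat x\|_{L^2}\big)$.
\end{proposition}

\begin{proof}
Put $K=\|\D x\|_2^2+\sum_Th_T^2|Z_T|^2$, and note that $|\Pi_eJ_e|=|U_e|/|\vec e\,|$. The function $z_T=\ip{Z_T,N_T}$ satisfies
\[
dz(e)=\ip{J_e,N_+}-(w_{+,e}+w_{-,e}\cos\alpha_e)\,du(e)+O(\ell_e|Z_-|).
\]
Multiply by $du(e)$ and sum. We have $\sum_edz(e)\,du(e)=0$ and $\cos\alpha_e=1+O(h^2)$. The Dirichlet energy $\sum(w_{+,e}+w_{-,e})\,du(e)^2$ is at least $c\sum du(e)^2$. Hence $\sum du(e)^2\le CK$, and by the definition of $J_e$ also $\sum|\Pi_e\,dZ(e)|^2\le CK$.

It remains to control the component of $dZ(e)$ along $\vec e$. The vectors $dZ(e)$, for the edges $e$ leaving a vertex $i$, are the sides of a closed polygon. Its signed area in the direction $N(i)$ is
\[
\mathcal A_i=\tfrac12\sum_{e=ij}\det(Z_-,Z_+,N(i)).
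\]
We claim that
\begin{equation}\label{eq:local}
c\sum_{e\ni i}|dZ(e)|^2\le-\mathcal A_i+C\Big(\sum_{e\ni i}|\Pi_e\,dZ(e)|^2+h_i^{-2}\rho_i^2\Big).
\end{equation}
For a star lying in the plane $N(i)^\perp$, Lemma \ref{lem:mink} says that $-\mathcal A_i$ is positive definite on the null space of the non-negative form in brackets. This gives \eqref{eq:local} for that star and for all nearby ones. After rescaling, the stars of $f$ are within $O(h)$ of a compact family of planar stars with positive dual area. The claim follows.

Each edge contributes to the areas at both of its ends, so
\[
\sum_i\mathcal A_i=\frac12\sum_{e=ij}\det\big(Z_-,\,dZ(e),\,N(i)-N(j)\big)=O\Big(\sum_e\ell_e|Z_-|\,|dZ(e)|\Big).
\]
Summing \eqref{eq:local} gives $\sum|dZ(e)|^2\le CK$. Finally, the terms $\sum h_i^2u_i^2+\sum h_T^2|Z_T|^2$ are at most $C\|\hat x\|_{L^2}^2+Ch^2\|x\|_{1,2}^2$, and the last term is absorbed.
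\end{proof}

\begin{lemma}[Consistency]\label{lem:cons}
Let $h\to0$, let $\|x\|_{1,2}$ be bounded, and let $\hat x\to\lambda=u_\infty+Z_\infty$ in $L^2$. For a continuous matrix function $\Xi$ and a smooth $W:M\to\R^3$, write $\Xi_e$ and $W_e$ for the averages over the two ends of $e$. Then $P(x)\to P(\lambda)$ and
\[
\sum_e\ip{\Xi_e\vec e,dZ(e)}\to\int\ip{\Xi\,dF\wedge dZ_\infty},\qquad\sum_e\ip{U_e,W_e}\to\int\ip{W,d\eta(\lambda)} .
\]
In particular, taking $\Xi$ scalar, $\D x\to\cD\lambda$ as distributions.
\end{lemma}

\begin{proof}
By (S2), $\eta\to\eta(\lambda)$ in $L^2$. For smooth $\Xi$, Stokes' theorem on each face turns the two sums into $\int\ip{d\hat\Xi\wedge df,Z}$ and $-\int\ip{d\hat W\wedge\eta}$. Pass to the limit and integrate by parts. Continuous $\Xi$ are obtained by uniform approximation, since $\sum\ell_e|dZ(e)|$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirac}(1)]
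Suppose $\dim\Ker\D\ge m$ along a sequence with $h\to0$. By Proposition \ref{prop:ell} we can choose $m$ elements of $\Ker\D$, bounded in $X_2$, whose functions $\hat x$ are orthonormal in $L^2$. By (S2) and Lemma \ref{lem:cons}, a subsequence converges to $m$ orthonormal elements of $\Ker\cD$.
\end{proof}

\section{Mean curvature half-density}\label{sec:half}

\begin{proof}[Proof of Theorem \ref{thm:dirac}(2)]
The smooth operator $(\cD,P)$ has index $-6g$, and its kernel consists of the constants. Its cokernel therefore has dimension $6g+4$. It consists of smooth triples $(\psi,W,a)$, where $\psi$ is paired with the real part of $\cD\lambda$.

By Lemma \ref{lem:coker}, the triples with $\psi=0$ are those with $W$ constant and $a=0$. So the components $\psi$ form a space $\mathcal S$ of dimension $6g+1$. It contains the constants, because $\cD\lambda$ is exact. Define
\[
\mathcal M(\lambda,r,b)=\Big(\cD\lambda-(2r+b)\,dA,\ P(\lambda),\ \int\lambda\,dA\Big),\qquad r\in\mathcal S,\ b\in\R^3 .
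\]
This operator is injective. Indeed, if it vanishes, then pairing with constant $W$ gives $b=0$, pairing with a triple having $\psi=r$ gives $r=0$, and then $\lambda=0$.

Put $r_i=2\int\chi_ir\,dA$, and define $\varrho_i$ in the same way. The discrete counterpart of $\mathcal M$ is
\[
\mathcal M_h(x,r,b)=\Big((\rho_i-r_i)_i,\ (U_e-b_e)_e,\ P(x),\ \int\hat x\,dA\Big).
\]
Its source and target have the same dimension. We claim that it is uniformly bounded below for $p=2$. Otherwise there are unit vectors, with $h\to0$, whose images tend to zero. By (S2) and Lemma \ref{lem:cons}, a subsequence converges to an element of $\Ker\mathcal M$, which is zero. Proposition \ref{prop:ell} then gives $\|x\|_{1,2}\to0$, a contradiction.

So $\mathcal M_h$ is uniformly invertible for $p=2$. By Lemma \ref{lem:scale} and \v Sne\u\i berg's theorem, it is uniformly invertible for some $p>2$. We have $\|(\varrho_i)\|_p\le C\delta$. By Lemma \ref{lem:nonlin} and the contraction principle, for small $\delta$ the system
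\[
\tilde\rho_i=\varrho_i+r_i,\qquad\tilde U_e=b_e,\qquad\tilde P=0,\qquad\int\hat x\,dA=0
\]
has exactly one solution in a ball of $X_p\times\mathcal S\times\R^3$ of mesh-independent radius. Its norm is at most $C\delta$, and Lemma \ref{lem:close} provides $\tilde f$. This ball is the neighbourhood meant in the theorem. The normalization consists of $\int\hat x\,dA=0$ and $\int\tilde f\,dA=\int f\,dA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirac}(3)]
By (S2), along a subsequence $r\to r_\infty$ and $x\to\lambda=u+Z$ uniformly, with $\|\lambda\|_{W^{1,p}}\le C\delta$. Let $R$ be the exponential of $v\mapsto v\times Z$. Then $d\tilde f\to e^uR\,dF$ uniformly. Hence $\tilde f$ converges to a conformal immersion $\tilde F\in W^{2,p}$ with $d\tilde F=e^uR\,dF$.

Write $R^{-1}dR\,v=v\times\zeta$. Then $\zeta=\Theta(Z)\,dZ$ for a smooth matrix function $\Theta$ with $\Theta(0)=\mathrm{Id}$. The angle $\tilde\alpha_e$ is unchanged when both faces are moved by a common similarity. With $v$ as in the proof of Lemma \ref{lem:nonlin}, this gives
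\[
(\tilde\alpha_e-\alpha_e)|\vec e\,|=\ip{\vec e,\Theta(Z_+)\,dZ(e)}+O(\ell_e|v|^2).
\]
The errors sum to $o(1)$, since $\max|v|\to0$ and $\sum\ell_e|v|$ is bounded. Apply Lemma \ref{lem:cons} with $\Xi=\psi\,\Theta(Z)^{\mathsf T}$ for smooth functions $\psi$. We obtain
\[
\ip{dF\wedge\zeta}=2(\varrho+r_\infty)\,dA .
\]

In a positive orthonormal frame, $2H=\ip{N,N_1\times F_2-N_2\times F_1}$. The normal of $\tilde F$ is $RN$, and $d(RN)=R(dN+N\times\zeta)$. It follows that $2(e^u\tilde H-H)\,dA=\ip{dF\wedge\zeta}$. This proves the formula for $\tilde H|d\tilde F|$.

It remains to see that the limit does not depend on the subsequence. The map
\[
(\lambda,r)\mapsto\Big(\ip{dF\wedge\zeta}-2r\,dA+d(e^uR\,dF),\ \Big(\int\omega_k\wedge e^uR\,dF\Big)_k,\ \int\lambda\,dA\Big)
\]
is $C^1$ on $W^{1,p}\times\mathcal S$, and it sends every subsequential limit to $(2\varrho\,dA,0,0)$. Its derivative at zero is $\mathcal M(\cdot,\cdot,0)$, which is injective and elliptic, hence bounded below. So the map is injective near zero, and the limit is unique for small $\delta$.
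\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}\label{ex:delaunay}\upshape
A mesh is Delaunay if $\cot\angle jki+\cot\angle ilj\ge0$ for all edges. In a $\theta$-regular mesh, the cotangents of two angles of a face sum to at least $\sin\theta$. So a $\theta$-regular Delaunay mesh has $A_i\ge\frac18\sin\theta\,\min_j\ell_{ij}^2$, and it is strongly $\theta'$-regular for some $\theta'$ depending only on $\theta$. Every $(M,ds^2)$ has arbitrarily fine meshes of this kind with a fixed $\theta$, even acute ones \cite{CM}.
\end{example}

\begin{example}[Conformal eversion]\label{ex:eversion}\upshape
Let $F$ be an isometric embedding of a sphere. By Smale's theorem \cite{Sma} there is a regular homotopy $G_t$ from $F$ to $-F$. Let $\psi_t$ be the orientation-preserving diffeomorphism that fixes three given points and makes $F_t=G_t\circ\psi_t$ conformal. It depends continuously on $t$ in $C^\infty$ \cite{EE}, and $\psi_0=\psi_1=\mathrm{id}$.

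Apply Theorem \ref{thm:family} with the chord lengths of $F$. Every sufficiently fine regular polyhedron $f=F|_V$ is joined to $-f$ by a path of immersed polyhedra with constant length cross-ratios. No such path can preserve the edge lengths, because the signed volume changes sign and is constant under flexes \cite{Sab}.
\end{example}

\begin{example}\label{ex:convex}\upshape
Let $F$ be an embedding with $H>0$. In spinor language, $\Ker\cD$ consists of the solutions of the equation $D_M\psi=H\psi$ for the intrinsic Dirac operator $D_M$. Hijazi and Montiel \cite{HM} proved that all of them are restrictions of constant spinors of $\R^3$, so $\dim\Ker\cD=4$. Constants always lie in $\Ker\D$. Hence $\dim\Ker\D=4$ on all sufficiently fine strongly regular meshes. For a smooth convex surface with positive curvature, all parts of Theorem \ref{thm:dirac} apply.
\end{example}

\begin{example}[Classes without realizations]\label{ex:no}\upshape
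A discrete conformal class with $n$ vertices determines a complete hyperbolic surface $\Sigma$ with $n$ cusps, whose shear coordinates are the logarithms of the length cross-ratios \cite{BPS}. Let $g\ge1$ and $n\ge3$. Choose $\Sigma$ so that a simple closed geodesic $c$ cuts off a compact subsurface of genus $g$. Take $c$ so short that the half-width $w$ of its collar exceeds its length.

Suppose some ideal triangulation of $\Sigma$ has a non-degenerate realization in $\R^3\subset\partial\mathbf H^4$. Mapping each ideal triangle to the one spanned by its vertices defines a $1$-Lipschitz map from $\Sigma$ to hyperbolic four-space $\mathbf H^4$. It sends each edge isometrically onto a geodesic. So every edge is globally minimizing in $\Sigma$.

Some edge crosses $c$ into the compact part and must return. Between the two crossings it leaves the collar, so it travels a distance of at least $2w$. The two crossing points are less than $w$ apart, a contradiction.
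\end{example}

\section{Discussion}

Theorem \ref{thm:main} shows that length cross-ratios impose, in the limit, exactly the constraint of conformality on a surface in space. The degenerate case of the linear theory also matches. Isothermic triangulated surfaces are those at which the conformality constraints are dependent \cite{LP2}, and Proposition \ref{prop:right} inverts these constraints uniformly near every smooth immersion that is not isothermic.

Several questions remain. The threshold $h_0$ comes from a compactness argument and is not explicit. For isothermic immersions we obtain convergence without a rate. Theorem \ref{thm:dirac} needs positive dual cells, although Theorem \ref{thm:main} does not.

Finally, all our estimates use the lower bound on the angles. In Example \ref{ex:no} the obstruction comes from a handle that contains no vertices, which suggests that only the density of the vertices should matter.

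\begin{conjecture}
For every $(M,ds^2)$ there is $\varepsilon>0$ such that, for every finite $\varepsilon$-dense set of points in $M$, some Delaunay triangulation with these vertices is conformally equivalent to an embedded polyhedron in $\R^3$.
\end{conjecture}

\end{document}
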